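\documentclass[11pt]{amsart}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vB}{\mathcal{B}}
\newcommand{\vC}{\mathcal{C}}
\newcommand{\vI}{\mathcal{I}}
\newcommand{\vT}{\mathcal{T}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\Ht}{\widetilde{\mathrm{Homeo}}_+(S^1)}
\newcommand{\ol}[1]{\overline{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Commutator length and fractional Dehn twist coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
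Let $S$ be a surface of genus at least two with one boundary component. We compute the commutator length and the stable commutator length of every element of the commutator subgroup of $\Mod(S)$, once it has been multiplied by a high enough power of the boundary twist. The stable commutator length is exactly half the fractional Dehn twist coefficient. Consequently this coefficient is the only homogeneous quasimorphism of defect one that takes the value one on the boundary twist. The same method extends the fibred face theorem of Thurston and Gabai to surface bundles over aspherical bases of any dimension, and produces surface bundles of any signature divisible by four whose sections attain the Milnor--Wood bound.
\end{abstract}

\maketitle

\section{Introduction}

The commutator length $\cl(h)$ of a mapping class $h$ is the least number of commutators whose product is $h$. It is the least genus of the base of a surface bundle with boundary monodromy $h$, so computing it is a minimal genus problem in dimension four. The same is true, up to finite covers, of the stable commutator length $\scl(h)=\lim \cl(h^n)/n$. Lower bounds are available from gauge theory \cite{EK}, and it is known which mapping classes have positive stable commutator length \cite{BBF}. Exact values are scarce. The main example is due to Baykur, Korkmaz and Monden \cite{BKM}: if $g\geq 2$ and $T_d\in\Mod(\Sigma_g^1)$ is the boundary twist of the genus $g$ surface with one boundary component, then $\cl(T_d^n)=\lfloor (n+3)/2\rfloor$ for $n>0$.

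The lower bound in their formula comes from one-dimensional dynamics. Nielsen's action on the circle at infinity lifts to an action of $\Mod(\Sigma_g^1)$ on $\RR$ with $T_d(x)=x+1$, and the translation number of $h$ is its fractional Dehn twist coefficient $c(h)$. Clay and Ghaswala \cite{CG}, building on Mann and Wolff \cite{MW}, showed that $T_d$ is cofinal in every left ordering, and that every faithful action on $\RR$ without global fixed points computes the same number $c(h)$. This suggests that $c(h)$ should be readable from the multiplication in the group alone, with no action or ordering. We show that it is, by extending the formula of \cite{BKM} from the identity to all mapping classes.

Write $r(h)$ for the largest integer $r$ such that $h(x)\geq x+r$ for all $x\in\RR$. It equals $\lfloor c(h)\rfloor$ if $c(h)$ is not an integer, and it equals $c(h)$ or $c(h)-1$ otherwise. Recall that $\Mod(\Sigma_g^1)$ is perfect for $g\geq3$.

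\begin{thm}\label{thm:cl}
Suppose that $g\geq 2$ and that $h$ lies in the commutator subgroup of $\Mod(\Sigma_g^1)$. For all sufficiently large $n$,
\[
\cl(T_d^n h)=\left\lfloor \frac{n+r(h)+3}{2}\right\rfloor .
\]
If $h$ is pseudo-Anosov, or if $c(h)\notin\ZZ$, this number is $\lceil (n+c(h)+1)/2\rceil$.
\end{thm}

The right-hand side is the lower bound that the action on $\RR$ imposes \cite{Wood,EHN}. So the content of Theorem \ref{thm:cl} is that all other obstructions disappear after enough twisting, however complicated the image of $h$ in $\Mod(\Sigma_g)$ may be.

The stable version holds in many subgroups as well. Call $H\leq \Mod(\Sigma_g^1)$ \emph{ample} if it contains $T_d$ and a finite-index subgroup of the kernel of $\Mod(\Sigma_g^1)\to\Mod(\Sigma_g)$. The whole group, the Torelli group and all finite-index subgroups containing $T_d$ are ample.

\begin{thm}\label{thm:scl}
Suppose that $g\geq2$, that $H\leq\Mod(\Sigma_g^1)$ is ample, and that $h\in H$ has a positive power in $[H,H]$. Whenever $|n|$ is sufficiently large,
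\[
\scl_H(T_d^nh)=\frac{|n+c(h)|}{2}.
\]
In particular $\scl_H(T_d^nh)$ is rational, and $c(h)=2\scl_H(T_d^nh)-n$ for all large $n$.
\end{thm}

Behind this is a rigidity statement for quasimorphisms. We write $D(\varphi)$ for the defect of $\varphi$.

\begin{thm}\label{thm:qm}
With $H$ and $h$ as in Theorem \ref{thm:scl}, there is a constant $C$ such that every homogeneous quasimorphism $\varphi:H\to\RR$ satisfies
\[
|\varphi(h)-\varphi(T_d)\,c(h)|\leq C\,\bigl(D(\varphi)-\varphi(T_d)\bigr).
\]
In particular, if $\varphi(T_d)=1$ and $D(\varphi)\leq1$ then $\varphi-c$ is a homomorphism. If moreover $H=\Mod(\Sigma_g^1)$, then $\varphi=c$.
\end{thm}

Translation numbers have defect at most one, so Theorem \ref{thm:qm} extends the translation number statement of \cite[Theorem 2]{CG} to quasimorphisms that need not come from an action. Unlike the characterisation of the coefficient for braids in \cite{FHT}, it assumes no monotonicity with respect to an ordering.

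Our arguments use very little about mapping class groups, and they also apply to the fundamental group of any surface bundle. For a $3$-manifold fibring over the circle, Thurston \cite{Thurston} showed that the fibre lies over the interior of a top-dimensional face of his norm ball, dual to the Euler class. Gabai \cite{Gabai} showed that the Gromov norm is twice the Thurston norm. The statement for the Gromov norm turns out to hold in every dimension.

\begin{thm}\label{thm:face}
Let $E\to B$ be an oriented bundle with closed fibre $F$ of genus at least two, over a finite aspherical complex. Let $e\in H^2(E;\ZZ)$ be the Euler class of the tangent bundle along the fibres. There is an open cone in $H_2(E;\RR)$ containing $[F]$ on which the Gromov norm is $\|\alpha\|=2|e(\alpha)|$. Every rational class in this cone has a positive multiple represented by a union of $\pi_1$-injective surfaces.
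\end{thm}

A section of a $\Sigma_g$-bundle over $\Sigma_k$, with $g,k\geq2$, has self-intersection at most $2k-2$ in absolute value, and this bound is sharp \cite{BKM}. It remains sharp when the signature is prescribed.

\begin{cor}\label{cor:sig}
Suppose that $g\geq3$ and $\sigma\in4\ZZ$. If $k$ is sufficiently large, then for every integer $n$ with $|n|\leq 2k-2$ there is a $\Sigma_g$-bundle over $\Sigma_k$ with signature $\sigma$ and a section of self-intersection $n$.
\end{cor}

The proofs assemble surfaces from pairs of pants, each of which attains equality in the Milnor--Wood inequality. Two ideas are borrowed. For Fuchsian groups, Calegari \cite{Faces} used Scott's theorem \cite{Scott} to show that the rotation quasimorphism is dual to a face of the scl norm ball (see also \cite{CL}). His results are the model for Theorems \ref{thm:scl} and \ref{thm:qm}, and we use Scott's theorem as he does. Computing homology with a restricted family of pants, starting from a four-term identity, follows the good pants homology of Kahn and Markovic \cite{KM} and the work of Liu and Markovic \cite{LM}. The new ingredients are a version of this computation that uses only the order structure of $\RR$ (Proposition \ref{prop:hom}), and a way of passing from a normal Fuchsian subgroup to the whole group (Proposition \ref{prop:reverse}).

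\subsection{Outline of the paper}
Section \ref{sec:background} recalls translation numbers and quasimorphisms, and describes the class of groups we work with. Section \ref{sec:mcg} shows that mapping class groups belong to this class. Section \ref{sec:pants} contains the two key propositions. We prove the formula of Theorem \ref{thm:cl} in Section \ref{sec:cl}, and its last sentence together with Theorems \ref{thm:scl} and \ref{thm:qm} in Section \ref{sec:scl}. Section \ref{sec:bundles} treats surface bundles. Section \ref{sec:limits} explains what the results do not give.

\section{Translation numbers and quasimorphisms}\label{sec:background}

\subsection{Translation numbers}
Let $\Ht$ be the group of homeomorphisms $f$ of $\RR$ with $f(x+1)=f(x)+1$. For such an $f$, set
\[
m(f)=\min_x\,(f(x)-x),\qquad \tau(f)=\lim_{n\to\infty}\frac{f^n(0)}{n}.
\]
Any two values of $f(x)-x$ differ by less than one. The translation number $\tau(f)$ lies between the least and greatest of these values. It equals an integer $p$ if and only if $f(x)=x+p$ for some $x$. See \cite{Ghys} for these facts.

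\begin{lem}[\cite{Wood,EHN}]\label{lem:wood}
If $f\in\Ht$ is a product of $k\geq1$ commutators, then $m(f)<2k-1$.
\end{lem}
\begin{proof}
If $m([a,b])\geq1$ then $aba^{-1}(y)\geq b(y)+1$ for all $y$, contradicting $\tau(aba^{-1})=\tau(b)$. So a commutator moves some point forward by less than one, and hence moves every point forward by less than two. Apply the first statement to the factor that acts first, and the second to the others.
\end{proof}

\subsection{Quasimorphisms}
A \emph{homogeneous quasimorphism} on a group $H$ is a function $\varphi:H\to\RR$ with $\varphi(h^n)=n\varphi(h)$ for $n\in\ZZ$, whose \emph{defect}
\[
D(\varphi)=\sup_{a,b}|\varphi(ab)-\varphi(a)-\varphi(b)|
\]
is finite. Such a function is invariant under conjugation and additive on commuting elements. The translation number is an example, with defect at most one. We use two theorems of Bavard \cite{Bavard} (see also \cite{scl}). First, $D(\varphi)=\sup_{a,b}|\varphi([a,b])|$. Second, if $h$ has a positive power in $[H,H]$ then
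\begin{equation}\label{eq:bavard}
\scl_H(h)=\sup_\varphi\frac{\varphi(h)}{2D(\varphi)},
\end{equation}
where $\varphi$ ranges over the homogeneous quasimorphisms of nonzero defect.

\subsection{Admissible triples}
Let $H$ be a group with a homomorphism to $\Ht$, not necessarily injective. We write $h(x)$, $m(h)$ and $\tau(h)$ for the quantities attached to the image of $h$. We call $(H,z,N)$ an \emph{admissible triple} if:
\begin{enumerate}
\item $z\in H$ is central and $z(x)=x+1$;
\item $N=N_0\times A$ is a normal subgroup of $H$, where $A$ is central in $H$ and acts trivially on $\RR$;
\item $z\in N_0$, and $N_0$ maps isomorphically onto the full preimage in $\Ht$ of a torsion-free cocompact Fuchsian group $\Delta$, acting on $\partial\HH^2=\RR/\ZZ$.
\end{enumerate}
The factor $A$ will be trivial except in the proof of Theorem \ref{thm:face}. Note that $(N,z,N)$ is admissible whenever $(H,z,N)$ is.

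\begin{lem}\label{lem:contract}
Let $(H,z,N)$ be admissible. If $X\subset\RR$ is a closed interval of length less than one and $Y\subset \RR$ is a nonempty open interval, then $a(X)\subset Y$ for some $a\in N$.
\end{lem}
\begin{proof}
We may assume that $Y$ has length less than one. The pairs of fixed points of elements of $\Delta$ are dense in $S^1\times S^1$. Take a high power of an element whose attracting point is in the image of $Y$ and whose repelling point is outside the image of $X$. Lift it to $N_0$ and adjust by a power of $z$.
\end{proof}

\section{Mapping class groups}\label{sec:mcg}

Fix $g\geq2$, and let $G=\Mod(\Sigma_g^1)$. Capping the boundary identifies $G/\langle T_d\rangle$ with the mapping class group $\Mod(\Sigma_{g,1})$ of the closed surface with a marked point. This group contains $\Delta=\pi_1(\Sigma_g)$ as a normal subgroup, and Nielsen's action of it on $\partial\HH^2$ extends the Fuchsian action of $\Delta$. The preimage $N$ of $\Delta$ in $G$ is the kernel of $G\to\Mod(\Sigma_g)$. It is the fundamental group of the unit tangent bundle $UT\Sigma_g$, with $T_d$ as the fibre \cite[Chapter 4]{FM}.

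\begin{lem}\label{lem:mcg}
There is a lift of Nielsen's action to an action of $G$ on $\RR$ for which $(G,T_d,N)$ is admissible and $\tau=c$. Moreover $[G,N]=N$.
\end{lem}
\begin{proof}
The coefficient $c$ is the translation number of the standard action of $G$ on $\RR$, in which $T_d(x)=x+1$ \cite[Theorem 4.16]{IK}; see also \cite[Section 5]{CG}. This action descends to an action of $\Mod(\Sigma_{g,1})$ on the circle. The image is infinite, since otherwise $c$ would be a nonzero homomorphism, while $H_1(G)$ is finite. Mann and Wolff \cite[Theorem 1.1]{MW} proved that every action of $\Mod(\Sigma_{g,1})$ on the circle with infinite image is semiconjugate to Nielsen's, up to orientation. Collapsing the gaps of the minimal set therefore gives a lift of Nielsen's action, and does not change translation numbers. Admissibility is then immediate, with $A$ trivial.

The group $N/[G,N]$ is the group of coinvariants of $H_1(UT\Sigma_g)$. It is generated by the fibre and the tangent lifts $\vec a$ of nonseparating simple closed curves $a$. If $b$ meets $a$ once, then $T_a(\vec b)=\vec b\pm\vec a$, so each $\vec a$ vanishes in the coinvariants. The tangent lifts of three nonseparating curves bounding a pair of pants sum to plus or minus the fibre, so the fibre vanishes too.
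\end{proof}

If $H\leq G$ is ample, then $(H,T_d,H\cap N)$ is also admissible. In this case $H\cap N$ is the fundamental group of a circle bundle with nonzero Euler number, so a positive power of $T_d$ lies in $[H,H]$. We will also use the fact that $c$ takes rational values \cite[Section 3]{HKM}.

\section{Pairs of pants}\label{sec:pants}

Throughout this section $(H,z,N)$ is an admissible triple.

\subsection{Two-sided elements and gluing}
Call $u\in H$ \emph{two-sided} if $u(x)>x$ for some $x$ and $u(y)<y$ for some $y$. Let $\vT$ be the set of two-sided elements. It is closed under inversion and conjugation. A two-sided element has a fixed point, so it has translation number zero and moves each point by less than one. Every nontrivial element of $\Delta$ has exactly one two-sided lift to $N_0$.

A \emph{pair of pants} is a triple $P=(u,v,w)$ of two-sided elements with $uvw=z$. There is a large supply of these.

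\begin{lem}\label{lem:pants}
For all $u,v\in\vT$ there is a pair of pants of the form $(u,a^{-1}va,w)$ with $a\in N$.
\end{lem}
\begin{proof}
Choose $x$ and $p$ with $u(x)>x$ and $v(p)>p$, and choose $y$ with $x-1<y<u(x)-1$. By Lemma \ref{lem:contract} there is $a\in N$ with $a([y,x])\subset(p,v(p))$. Then $v'=a^{-1}va$ satisfies $v'(y)>x$, so $uv'(y)>y+1$. At a fixed point $q$ of $v'$ we have $uv'(q)<q+1$. Hence $z^{-1}uv'$ is two-sided, and we take $w$ to be its inverse.
\end{proof}

We picture a pair of pants as an oriented three-holed sphere, with boundary circles labelled by the conjugacy classes of $u$, $v$ and $w$. Two boundary circles may be glued when their labels are mutually inverse.

\begin{lem}\label{lem:glue}
Suppose that a connected surface of genus $k$, with boundary labels $u_1,\dots,u_b$, is glued from pairs of pants. Then $z^{2k-2+b}$ is a product of $k$ commutators and one conjugate of each $u_i$. If some of the triples used have central products other than $z$, the same holds with $z^{2k-2+b}$ replaced by the product of all the central elements involved.
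\end{lem}
\begin{proof}
There are $2k-2+b$ pants. The factors in such an expression may be reordered at the cost of conjugating them, and the whole expression may be conjugated. Now perform the gluings one at a time. Gluing two different components multiplies two expressions, arranged so that one ends in $u$ and the other begins with $u^{-1}$. Gluing a component to itself raises the genus by one, and merges a conjugate of $u$ and a conjugate of $u^{-1}$ into a commutator.
\end{proof}

Let $\vC$ be the abelian group generated by the conjugacy classes of two-sided elements, subject to the relations $u+u^{-1}=0$. The \emph{boundary} of $P=(u,v,w)$ is $\partial P=u+v+w\in\vC$. Let $\vB\subset\vC$ be the set of finite sums of boundaries of pants. A finite family of pants with total boundary zero can be glued into closed surfaces, and we call such a family \emph{closed}. A family with total boundary $u\in\vT$ can be glued so that one circle, labelled $u$, remains.

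\subsection{Pants compute first homology}
The next proposition says that the relations coming from pants are enough to recover the abelianisation of $H$.

\begin{prop}\label{prop:hom}
Let $\Omega$ be an abelian group and $\zeta\in\Omega$. Let $u\mapsto[u]$ be a conjugation-invariant function $\vT\to\Omega$ such that $[u^{-1}]=-[u]$, and such that $[u]+[v]+[w]=\zeta$ for every pair of pants $(u,v,w)$. Then there are a homomorphism $\theta:H\to\Omega$ and an element $t\in\Omega$ with
\[
[u]=\theta(u)+t\quad\text{for all }u\in\vT,\qquad 2t=0,\qquad \theta(z)+t=\zeta .
\]
\end{prop}
\begin{proof}
Let $\vI$ be the set of nonempty open intervals of length less than one. For $J,K\in\vI$ put
\[
\Hom(J,K)=\{f\in H\mid f(\ol J)\subset K\}.
\]
These sets are nonempty by Lemma \ref{lem:contract}. Each $\Hom(K,K)$ is contained in $\vT$. Conversely every $u\in\vT$ lies in some $\Hom(K,K)$: take $K=(x,y)$ with $u(x)>x$, $u(y)<y$ and $x<y<x+1$.

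\smallskip
\emph{Step 1: a four-term identity.} We claim that for $I,K\in\vI$ and $a,a'\in\Hom(K,I)$,
\begin{equation}\label{eq:square}
[af]-[a'f]\ \text{ is the same for all $f\in H$ with } f(\ol I)\subset\ol K .
\end{equation}
Write $K=(k_0,k_1)$ and $I=(i_0,i_1)$. Choose $\eta>0$ such that $a(k_0)$ and $a'(k_0)$ exceed $i_0+\eta$. Then choose $x\in(k_1,k_0+1)$ so close to $k_0+1$ that $a(x)$ and $a'(x)$ exceed $i_0+\eta+1$. By Lemma \ref{lem:contract} there is $b\in N$ with $b([k_0,x])\subset(i_0,i_0+\eta)$. Then $b\in\Hom(K,I)$, and
\[
a(x)>b(x)+1,\qquad a(k_0)<b(k_0)+1 .
\]
So $w=z^{-1}ab^{-1}$ is two-sided. For $f$ as in \eqref{eq:square}, both $af$ and $bf$ lie in $\Hom(I,I)$, so $(af,(bf)^{-1},w^{-1})$ is a pair of pants. Thus $[af]-[bf]=[w]+\zeta$, which does not depend on $f$. The same applies to $a'$, and subtracting proves the claim.

\smallskip
\emph{Step 2: an additive function.} Fix $I\in\vI$. For each $K\in\vI$ choose $a_K\in\Hom(K,I)$ and $b_K\in\Hom(I,K)$. For $f\in\Hom(J,K)$ define
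\[
\Phi(f;J,K)=[a_Kfb_J]-[a_Kb_K].
\]
If also $h\in\Hom(K,L)$, then \eqref{eq:square}, applied to $a_Lh$ and $a_K$, gives
\[
[a_Lhfb_J]-[a_Kfb_J]=[a_Lhb_K]-[a_Kb_K].
\]
This rearranges to
\begin{equation}\label{eq:functor}
\Phi(hf;J,L)=\Phi(h;K,L)+\Phi(f;J,K).
\end{equation}

\smallskip
\emph{Step 3: removing the dependence on intervals.} For $J,K\in\vI$ that intersect, choose $L\in\vI$ with $\ol L\subset J\cap K$, and set
\[
\epsilon(J,K)=\Phi(id;L,K)-\Phi(id;L,J).
\]
Any two choices of $L$ have their closures inside a third, so by \eqref{eq:functor} the choice does not matter. It follows that $\epsilon$ is a \v{C}ech $1$-cocycle for the cover $\vI$ of $\RR$. Since $H^1(\RR;\Omega)=0$, there is a function $p:\vI\to\Omega$ with $\epsilon(J,K)=p(K)-p(J)$. When $\ol J\subset K$, equation \eqref{eq:functor} gives $\epsilon(J,K)=\Phi(id;J,K)$. Therefore
\[
\theta(f;J,K)=\Phi(f;J,K)-p(K)+p(J)
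\]
satisfies \eqref{eq:functor} and vanishes when $f=id$. So it is unchanged when $J$ or $K$ is replaced by an interval whose closure it contains, provided that $f$ still lies in $\Hom(J,K)$.

For any $f$ and $J$, the interval $f(\ol J)$ has length less than one, so a suitable $K$ exists. Any two suitable choices of $K$ contain the closure of a third, so $\theta(f;J,K)$ does not depend on $K$. It then takes equal values on intersecting intervals $J$, and so it does not depend on $J$ either. We obtain a function $\theta:H\to\Omega$, which is a homomorphism by \eqref{eq:functor}.

\smallskip
\emph{Step 4: comparing $\theta(u)$ with $[u]$.} For $u\in\Hom(K,K)$, conjugation invariance gives
\[
\theta(u)=\Phi(u;K,K)=[u\,b_Ka_K]-[a_Kb_K].
\]
Apply \eqref{eq:square} with both intervals equal to $K$, comparing $f=b_Ka_K$ with $f=id$. It shows that $[u\,b_Ka_K]-[u]$ is independent of $u\in\Hom(K,K)$. So $[u]-\theta(u)$ is a constant $t_K$ on $\Hom(K,K)$. The elements $b_Ka_K\in\Hom(K,K)$ and $a_Kb_K\in\Hom(I,I)$ are conjugate, so $t_K=t_I$ for all $K$. Call this common value $t$. The relation $[u^{-1}]=-[u]$ gives $2t=0$, and any pair of pants gives $\theta(z)+3t=\zeta$.
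\end{proof}

\subsection{Reversing a pair of pants}
Proposition \ref{prop:hom} will produce integral combinations of pants with a prescribed boundary. To build surfaces we need the coefficients to be nonnegative. We begin with pants whose entries lie in $N$.

\begin{lem}\label{lem:fuchsian}
Every pair of pants in $N$ belongs to a closed family of pants in $N$.
\end{lem}
\begin{proof}
Let $\Sigma=\HH^2/\Delta$. By a theorem of Goldman \cite{Goldman}, a representation of the fundamental group of a three-holed sphere in $\mathrm{PSL}_2(\RR)$, hyperbolic on the boundary, is the holonomy of a hyperbolic structure with geodesic boundary exactly when its relative Euler number is $\pm1$. The sign records the orientation. So, for one of the orientations of $\Sigma$, pairs of pants in $N_0$ correspond to hyperbolic three-holed spheres with geodesic boundary that are locally isometrically immersed in $\Sigma$, preserving orientation.

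Let $Y$ be the three-holed sphere given by a pair of pants $P$ in $N_0$. It is the convex core of the cover of $\Sigma$ associated with a finitely generated subgroup. By Scott's theorem \cite{Scott}, any compact subset of such a cover embeds in an intermediate finite cover of $\Sigma$. So $Y$ embeds in a finite cover $\Sigma'$.

We may assume that the complement of $Y$ is connected. Otherwise each complementary component has at most two boundary circles, and so has positive genus. Choose a nonseparating curve in each component and pass to the double cover dual to their union. There $Y$ has two lifts, and either one has connected complement. Now cut the complement of $Y$ into pants along geodesics. Together with $P$, these form a closed family in $N_0$.

A general pair of pants in $N$ has the form $(us_1,vs_2,ws_3)$, where $(u,v,w)$ is a pair of pants in $N_0$ and $s_1s_2s_3=id$ in $A$. Take the closed family just built for $(u,v,w)$. We must multiply the labels of the other pants by elements of $A$, so that the three multipliers on each pair of pants have trivial product and glued circles receive inverse multipliers. This asks for an $A$-valued flow on the dual graph of the complement of $Y$, with prescribed inflow of total zero. Such a flow exists because the graph is connected.
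\end{proof}

\begin{prop}\label{prop:reverse}
Every pair of pants in $H$ belongs to a closed family. Equivalently, $\vB$ is a subgroup of $\vC$.
\end{prop}
\begin{proof}
Let $\vB_0\subset\vB$ be the set of sums of boundaries of pants in $N$. It is a subgroup of $\vC$ by Lemma \ref{lem:fuchsian}. Apply Proposition \ref{prop:hom} to $(N,z,N)$, with $\Omega=\vC/\vB_0$, $\zeta=0$ and $[u]$ the class of $u$. We get a homomorphism $\theta:N\to\vC/\vB_0$ with $[u]=\theta(u)+t$ on $N\cap\vT$, where $\theta(z)=t$ and $2t=0$. The function $[\,\cdot\,]$ is invariant under conjugation by all of $H$, and $N$ is generated by $z$ and $N\cap\vT$. Hence $\theta$ vanishes on $[H,N]$.

Let $P=(u,v,w)$ be a pair of pants in $H$. Two applications of Lemma \ref{lem:pants} give pairs of pants
\[
P_1=(w^{-1},v_1^{-1},x),\qquad P_2=(x^{-1},u_1^{-1},y),
\]
where $v_1$ and $u_1$ are conjugates of $v$ and $u$ by elements of $N$. Then $w^{-1}v_1^{-1}u_1^{-1}y=z^2$. Modulo $[H,N]$ we have $u_1\equiv u$ and $v_1\equiv v$, and $w^{-1}v^{-1}u^{-1}=z^{-1}$. So $y\equiv z^3$ modulo $[H,N]$.

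Since $N$ is normal, $y$ lies in $N$, and $[y]=3t+t=0$. Thus the chain $y$ lies in $\vB_0$, and so does $-y$. Finally
\[
-\partial P=\partial P_1+\partial P_2-y\in\vB.\qedhere
\]
\end{proof}

We record the combination of the two propositions, taking $\Omega=\vC/\vB$ and $\zeta=0$.

\begin{cor}\label{cor:theta}
There is a homomorphism $\theta:H\to\vC/\vB$ with $2\theta(z)=0$, such that the class of each $u\in\vT$ is $\theta(zu)$.
\end{cor}

\section{Commutator length}\label{sec:cl}

In this section $(H,z,N)$ is an admissible triple with $N\subset[H,H]$. We first treat two-sided elements, and then reduce to that case.

\begin{prop}\label{prop:fill}
If $u\in\vT\cap[H,H]$, then for all sufficiently large $k$ the element $z^{2k-1}u$ is a product of $k$ commutators.
\end{prop}
\begin{proof}
Let $\Omega$ be the quotient of $\vC\oplus\ZZ\zeta$ by the elements $\partial P-\zeta$, where $P$ ranges over all pairs of pants. Apply Proposition \ref{prop:hom}. Since $z\in[H,H]$, we have $\theta(z)=0$ and $t=\zeta$. So in $\Omega$ we have $2\zeta=0$, and $[w]=\zeta$ for all $w\in\vT\cap[H,H]$.

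The second relation says that each such $w$ is the boundary of an integral combination of pants. By Proposition \ref{prop:reverse} it is the total boundary of a family of pants. Glue this family and discard the closed components. We get a connected surface whose only boundary circle is labelled $w$.

The first relation gives an integral combination of pants with boundary zero whose coefficients sum to $2$. By Proposition \ref{prop:reverse}, we can add a closed family $Q$ so that all coefficients become nonnegative. The result is a closed family $Q'$. Both families contain an even number of pants, say $2q$ and $2q+2$. Glue each into closed surfaces, and call the components that arise $R_1,\dots,R_\ell$. The dual graph of $R_j$ is trivalent and so contains a cycle. Hence one of the gluing curves of $R_j$ is nonseparating. Let $v_j^{\pm1}$ be its labels.

Starting from $u^{-1}$ and applying Lemma \ref{lem:pants} repeatedly, build a connected planar surface with boundary labels
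\[
u^{-1},\ v_1,\ v_1^{-1},\ \dots,\ v_\ell,\ v_\ell^{-1},\ w
\]
for some $w\in\vT$. By Lemma \ref{lem:glue}, $w\in[H,H]$. Glue $v_j$ to $v_j^{-1}$ for each $j$, and cap off $w$ with a connected surface bounded by $w^{-1}$. We obtain a connected surface $R$ with boundary $u^{-1}$ which contains each $v_j$ as a gluing curve.

Cut $R$ along $v_j$ and insert a copy of $R_j$ cut along $v_j$. The result is still connected and still contains each $v_j$. Inserting all the components coming from $Q$ raises the genus by $q$, and inserting those coming from $Q'$ raises it by $q+1$. Every large integer is a nonnegative combination of $q$ and $q+1$, so we can realise every sufficiently large genus $k$. Lemma \ref{lem:glue} finishes the proof.
\end{proof}

\begin{lem}\label{lem:split}
Suppose that $f\in H$ satisfies $y\leq f(y)<y+1$ for some $y$. Then $f=uv$ with $u\in\vT$ and $v\in\vT\cap N$.
\end{lem}
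\begin{proof}
Choose $x<y$ with $f(y)<x+1$. Then $y<x+1$, so $f(y)<f(x)+1$. Choose $\eta>0$ such that $f(y)+\eta$ is less than both $x+1$ and $f(x)+1$. By Lemma \ref{lem:contract} there is $v\in N$ with
\[
v([y,x+1])\subset(f(y),f(y)+\eta).
\]
Then $v(y)>y$ and $v(x+1)<x+1$, so $v$ is two-sided. Also $v(y)>f(y)$ and $v(x)<f(x)$, so $u=fv^{-1}$ is two-sided.
\end{proof}

\begin{thm}\label{thm:general}
Let $(H,z,N)$ be admissible with $N\subset[H,H]$. Let $h\in[H,H]$ and $r=\lfloor m(h)\rfloor$. For all sufficiently large $n$,
\[
\cl_H(z^nh)=\left\lfloor\frac{n+r+3}{2}\right\rfloor .
\]
\end{thm}
\begin{proof}
If $z^nh$ is a product of $k\geq1$ commutators, then $n+r\leq 2k-2$ by Lemma \ref{lem:wood}. This is the lower bound.

The element $f=z^{-r}h$ satisfies the hypothesis of Lemma \ref{lem:split}, so it is a product of two elements of $\vT\cap[H,H]$. A two-sided element has a fixed point, so the lemma applies again to one of these factors. Hence $f$ is also a product of three elements of $\vT\cap[H,H]$. Apply Proposition \ref{prop:fill} to each factor. For all large $k$, both $z^{2k-2}f$ and $z^{2k-3}f$ are then products of $k$ commutators. These are the elements $z^nh$ with $\lfloor(n+r+3)/2\rfloor=k$.
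\end{proof}

By Lemma \ref{lem:mcg}, Theorem \ref{thm:general} applies to $\Mod(\Sigma_g^1)$ and gives the formula in Theorem \ref{thm:cl}. The last sentence of that theorem is proved in the next section.

\section{Stable commutator length and quasimorphisms}\label{sec:scl}

An element with a fixed point need not be two-sided, as Dehn twists show. The next lemma, which goes back to Nielsen's analysis of fixed points at infinity, lets us work around this.

\begin{lem}\label{lem:nielsen}
Let $(H,z,N)$ be admissible with $A$ trivial, and suppose that $f\in H$ has a fixed point. Then either $f$ is two-sided, or $f$ commutes with some $v\in\vT\cap N$. In the second case $fv^j$ is two-sided for all large $j$.
\end{lem}
\begin{proof}
Conjugation by $f$ induces an automorphism $\alpha$ of $\Delta$. Write $\bar f$ for the action of $f$ on the circle, and let $\xi$ be a fixed point of $\bar f$. Since $\Delta$ is cocompact, $\xi$ is a conical limit point. That is, there are distinct $\delta_n\in\Delta$ and points $p\neq q$ such that $\delta_n^{-1}\xi\to p$, and $\delta_n^{-1}x\to q$ for all $x\neq\xi$. Put
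\[
f_n=\delta_n^{-1}\bar f\delta_n=\gamma_n\bar f,\qquad\text{where }\gamma_n=\delta_n^{-1}\alpha(\delta_n)\in\Delta .
\]

Suppose first that the $\gamma_n$ are distinct. By the convergence property of $\Delta$, after passing to a subsequence there are points $a$ and $b$ such that $f_n\to a$ locally uniformly on $S^1\setminus\{b\}$. For each $y\in\{p,q\}$ there is a sequence $y_n\to y$ with $f_n(y_n)\to y$. Indeed, take $y_n=\delta_n^{-1}\xi$ for $p$, and $y_n=\delta_n^{-1}x$ with $x\neq\xi$ for $q$. So $p$ and $q$ both lie in $\{a,b\}$, and $a\neq b$. For large $n$, then, $f_n$ maps a closed arc about $a$ into its interior, and so has a two-sided lift. Hence $\bar f$ has a two-sided lift. Only one lift of $\bar f$ has a fixed point, so $f$ is two-sided.

Otherwise $\gamma_n=\gamma_{n'}$ for some $n\neq n'$, and $\alpha$ fixes the nontrivial element $\delta_{n'}\delta_n^{-1}$. Then $f$ commutes with the two-sided lift $v\in N$ of this element. The attracting fixed points of $v$ form one $\ZZ$-orbit, which $f$ preserves. As $\tau(f)=0$, it fixes each of them. If $v(x)>x$, then $fv^j(x)$ converges to an attracting fixed point of $v$ greater than $x$. The same holds with the inequalities reversed. So $fv^j$ is two-sided for large $j$.
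\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:cl}]
It suffices to show that $r(h)=\lceil c(h)\rceil-1$ in the two stated cases. If $c(h)\notin\ZZ$, then $h(x)-x$ is never an integer, and this is clear. Suppose that $h$ is pseudo-Anosov and $c(h)\in\ZZ$. We must show that $f=T_d^{-c(h)}h$ is two-sided. By Lemma \ref{lem:nielsen} we may assume that $f$ commutes with some $v\in\vT\cap N$. Pseudo-Anosov elements of $\Mod(\Sigma_{g,1})$ have virtually cyclic centralisers, so $f^i=v^jT_d^{\,l}$ with $i,j\neq0$. Comparing translation numbers gives $l=0$. So $f^i$ is two-sided, and therefore so is $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qm}]
Write $z=T_d$. Let $\varphi$ be a homogeneous quasimorphism on $H$, and put $\varepsilon=D(\varphi)-\varphi(z)$. Then $\varphi$ extends to a homomorphism $\vC\to\RR$. For a pair of pants $P=(u,v,w)$ we have $\varphi(uv)=\varphi(z)-\varphi(w)$, so
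\begin{equation}\label{eq:pantsbound}
-\varphi(\partial P)\leq\varepsilon .
\end{equation}
Summing over a nonempty closed family shows that $\varepsilon\geq0$.

Choose $q>0$ such that $h^q\in[H,H]$ and $p=qc(h)$ is an integer. Then $f=z^{-p}h^q$ has a fixed point. Define a chain $X\in\vC$ as follows. If $f$ is two-sided, let $X=f$. Otherwise let $X=(fv^j)-j\cdot v$, with $v$ and $j$ as in Lemma \ref{lem:nielsen}. In both cases
\[
\varphi(X)=\varphi(f)=q\bigl(\varphi(h)-\varphi(z)c(h)\bigr).
\]
By Corollary \ref{cor:theta}, the class of $X$ in $\vC/\vB$ differs from $\theta(f)=-p\,\theta(z)$ by a multiple of $\theta(z)$. So $2X$ and $-2X$ both lie in $\vB$. Say that each is the total boundary of at most $L$ pairs of pants, and note that $L$ does not depend on $\varphi$. Then \eqref{eq:pantsbound} gives $2|\varphi(X)|\leq L\varepsilon$. This is the required inequality, with $C=L/2q$.

If $\varphi(z)=1$ and $D(\varphi)\leq1$, then $\varepsilon=0$, so $\varphi-c$ vanishes on $[H,H]$. By Bavard's formula for the defect, $\varphi-c$ is a homomorphism. When $H=\Mod(\Sigma_g^1)$ the abelianisation is finite, so this homomorphism is zero.
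\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scl}]
Let $C$ be as in Theorem \ref{thm:qm}, and suppose that $n+c(h)\geq C$. With $\varphi$ and $\varepsilon\geq0$ as above,
\[
\varphi(T_d^nh)\leq(n+c(h))\,\varphi(T_d)+C\varepsilon\leq(n+c(h))\,D(\varphi).
\]
By \eqref{eq:bavard}, $\scl_H(T_d^nh)\leq(n+c(h))/2$. The quasimorphism $c$ has defect at most one. It is not a homomorphism on $H$, since a power of $T_d$ lies in $[H,H]$. So \eqref{eq:bavard} also gives the reverse inequality. For negative $n$, apply this to $h^{-1}$.
\end{proof}

\section{Surface bundles}\label{sec:bundles}

We use the usual dictionary between central extensions and surfaces. Suppose that a group $\Pi$ has a central extension with class $\beta$, and that a homomorphism $\pi_1(\Sigma_k)\to\Pi$ is given. Lift the images of the standard generators. The product of the $k$ commutators of these lifts is the value of $\beta$ on the fundamental class.

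\begin{proof}[Proof of Theorem \ref{thm:face}]
The space $E$ is aspherical. Its fundamental group $\Pi$ acts by conjugation on the normal subgroup $\Delta=\pi_1(F)$, which gives a homomorphism $\Pi\to\Mod(\Sigma_{g,1})$. The extension $\Mod(\Sigma_g^1)\to\Mod(\Sigma_{g,1})$ pulls back to a central extension of $\Pi$ by $\langle z\rangle$, with class $\pm e$. Choose signs and orientations so that this class is $e$ and $e([F])=2g-2$.

Choose $\beta\in H^2(\Pi;A)$, with $A$ free abelian of finite rank, whose kernel on $H_2(\Pi;\QQ)$ is the line spanned by $[F]$. Let $H$ be the central extension of $\Pi$ by $\langle z\rangle\times A$ with class $(e,\beta)$. It acts on $\RR$ through $\Mod(\Sigma_g^1)$. Since $\beta$ restricts to zero on $\Delta$, the preimage of $\Delta$ has the form $N=N_0\times A$, and $(H,z,N)$ is admissible.

Call a map $\Sigma_k\to E$ \emph{maximal} if $k\geq2$ and $e$ evaluates to $2k-2$ on it. Let $\mathcal K\subset H_2(E;\QQ)$ be the set of classes that have a positive multiple represented by a union of maximal surfaces. It is closed under sums and positive rational multiples, and it contains $[F]$. We claim that for each integral class $\alpha$ there is $\lambda\in\QQ$ with $\alpha+\lambda[F]\in\mathcal K$.

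Put $s=\beta(\alpha)\in A$. Representing $\alpha$ by a surface shows that $z^{e(\alpha)}s\in[H,H]$. So the homomorphism of Corollary \ref{cor:theta} satisfies $2\theta(s)=0$. Take any pair of pants $(u,v,w)$. The element $su$ is two-sided, and the chain $su+v+w$ has class $\theta(s)$ in $\vC/\vB$. Hence some family of pants has total boundary $-2(su+v+w)$. Add two copies of the triple $(su,v,w)$, whose product is $zs$, and glue everything into closed surfaces.

By Lemma \ref{lem:glue}, a component of genus $k_j$ expresses $z^{2k_j-2}s^{m_j}$ as a product of $k_j$ commutators, where $\sum m_j=2$. These expressions define maximal surfaces in $E$. The value of $\beta$ on their union is $2\beta(\alpha)$, so the union represents $2\alpha$ plus a rational multiple of $[F]$. This proves the claim.

Apply the claim to the elements of a basis and their negatives. It follows that $\mathcal K$ contains every rational class in some open cone about $[F]$. A surface of genus $k\geq 2$ has simplicial volume $4k-4$, so $\|\alpha\|\leq2e(\alpha)$ on $\mathcal K$. The reverse inequality holds because the Euler class of a circle action has a representative of norm $1/2$ (see \cite{Ghys}). Equality extends to the real classes in the cone by continuity. Finally, by Matsumoto's theorem \cite{Matsumoto}, an action of $\pi_1(\Sigma_k)$ on the circle with Euler number $2k-2$ is semiconjugate to a Fuchsian action. It is therefore faithful, so maximal surfaces are $\pi_1$-injective.
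\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sig}]
For $g\geq3$, the signature of surface bundles defines a homomorphism from $H_2(\Mod(\Sigma_g);\ZZ)$ onto $4\ZZ$ \cite{Meyer}. Let $M$ be the central extension of $\Mod(\Sigma_g)$ by $\langle s\rangle\cong\ZZ$ whose class is one quarter of the signature. Then $s\in[M,M]$.

Let $H$ be the fibre product of $G=\Mod(\Sigma_g^1)$ and $M$ over $\Mod(\Sigma_g)$, acting on $\RR$ through $G$. The kernel of $H\to M$ is a copy of $N$, and $(H,T_d,N)$ is admissible. By Lemma \ref{lem:mcg} we have $[H,N]=N$. So $N\subset[H,H]$, and it follows that $s\in[H,H]$.

Let $j=\sigma/4$. Since $s$ acts trivially, Theorem \ref{thm:general} applied to $s^{\pm j}$ gives
\[
\cl_H(T_d^ns^{\pm j})=\lfloor(|n|+3)/2\rfloor
\]
for all but finitely many $n\in\ZZ$. The finitely many exceptions have bounded commutator length. So for large $k$, every $T_d^ns^{\pm j}$ with $|n|\leq2k-2$ is a product of $k$ commutators. Such a product defines a homomorphism $\pi_1(\Sigma_k)\to\Mod(\Sigma_{g,1})$, that is, a $\Sigma_g$-bundle with a section. Up to sign conventions, the section has self-intersection $n$ and the bundle has signature $\pm\sigma$. Both signs of each occur independently, so the corollary follows.
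\end{proof}

\section{Small twisting, marked points and more boundary components}\label{sec:limits}

Our results say nothing about a mapping class before it has been twisted. In particular they do not decide whether stable commutator length is always rational on $\Mod(\Sigma_g^1)$, and we have not obtained a general estimate for how large $n$ must be.

The required amount of twisting really does depend on $h$. Let $a$ be an essential separating curve that is not parallel to the boundary, and let $h=T_a^j$. Then $c(h)=0$ \cite[Section 6]{CG}. On the other hand, $T_a$ has stable commutator length $\kappa>0$ in $\Mod(\Sigma_g)$ \cite{EK}. So $\scl(T_d^nh)\geq j\kappa$, and the formula of Theorem \ref{thm:scl} fails for $|n|<2j\kappa$.

The restriction on the surface is also needed. Let $S$ be obtained from $\Sigma_g^1$, with $g\geq2$, by adding one marked point or a second boundary component. Let $c$ be the fractional Dehn twist coefficient at the original boundary component $d$. Let $a$ be a curve that separates the genus from $d$ and from the new point or component. Then $c(T_a)=0$, again by \cite[Section 6]{CG}. Forgetting the point, or capping the new component with a disc, gives a homomorphism $\Mod(S)\to\Mod(\Sigma_g^1)$ that sends both $T_a$ and $T_d$ to the boundary twist. Therefore
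\[
\scl(T_d^nT_a)\geq\frac{n+1}{2}>\frac{n+c(T_a)}{2}\qquad\text{for all }n>0 .
\]
Pulling back the coefficient under this homomorphism gives a second homogeneous quasimorphism of defect one with value one on $T_d$. So neither Theorem \ref{thm:scl} nor Theorem \ref{thm:qm} holds for $S$.

\end{document}
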